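\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,microtype}
\usepackage[a4paper,margin=23mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{external}{External input}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\Rap}{\operatorname{RapDec}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\one}{\mathbf1}
\newcommand{\Nbh}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\w}{\mathsf w}
\newcommand{\pc}{p_{\mathrm c}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks[2]
\title[The $k$-linear restriction estimate]{The $k$-linear restriction estimate in $\mathbb R^n$ and its endpoint}
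\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove the $k$-linear extension estimate for transverse curved hypersurfaces in $\R^n$, for every $2\le k\le n-1$ and every product exponent above $\pc=2(n+k)/(k(n+k-2))$. Below $\pc$ we find the sharp growth in the radius. We also prove the estimate at $\pc$, globally and with no loss, provided that no second fundamental form has split signature on the common tangent space. This includes paraboloids, spheres and cones, and it is automatic when $n-k$ is odd. The tools are polynomial partitioning, Guth's visibility theorem, a heat-flow inequality for conservation laws, and the almost orthogonality of near-extremal sets.
\end{abstract}
\maketitle

\section{Introduction}

Restriction theory asks how much a wave must spread when its frequencies lie on a hypersurface. For one wave with an $L^2$ density the sharp answer is the Tomas--Stein theorem \cite{Tomas}, which rests on curvature. A product of waves travelling in independent directions has a second source of decay, namely transversality.

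For two waves the sharp exponent was found by Wolff \cite{Wolff} for the cone and by Tao \cite{Tao} for the paraboloid. The endpoint is due to Tao \cite{TaoEnd} for the cone, and to Lee \cite{Lee} and Yang \cite{Yang} for the paraboloid. For $k$ waves and no curvature, Bennett, Carbery, and Tao \cite{BCT} reached the exponent $2/(k-1)$ with a small power loss. With curvature, the $k$-linear restriction conjecture predicts the range
\begin{equation}\label{conj}
 p\ge\pc=\frac{2(n+k)}{k(n+k-2)}.
\end{equation}
See \cite{Bennett}, and \cite[Conjecture~1.2]{BC} for the general geometric form used here.

Guth \cite{GuthII} proved a weaker $k$-broad estimate for all $k$. Bejenaru proved the $k$-linear estimate for $p>\pc$ for surfaces with a conical structure \cite{BejMulti}, and for general surfaces when $k=n-1$ \cite{BejCurv}. Temur \cite{Temur} recently did the same for $k=n-2$. He also mentions a manuscript claiming all $k$, and reports counterexamples to the abstract theorem on which it relies; we have not seen that manuscript. For the paraboloid we know of no earlier proof in any case with $3\le k\le n-3$, and of no endpoint estimate with $k\ge3$.

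Throughout the paper,
\[
 2\le k\le n-1,\qquad \ell=n-k,\qquad \beta=k+\frac\ell2,
 \qquad\text{so that}\qquad \pc=\frac{2\beta}{k(\beta-1)}.
\]
Let $S_1,\ldots,S_k$ be compact pieces of smooth hypersurfaces in $\R^n$, with unit normals $N_j$, shape operators $A_j$, and extension operators
\[
 E_jf(x)=\int_{S_j}e^{ix\cdot\zeta}f(\zeta)\,d\sigma_j(\zeta).
\]
For all choices of $\zeta_j\in S_j$ we assume that
\begin{equation}\label{trans}
 N_1(\zeta_1)\wedge\cdots\wedge N_k(\zeta_k)\ne0.
\end{equation}
The tangent spaces then meet in a subspace $W$ of dimension $\ell$. We also assume that
\begin{equation}\label{curv}
 \text{each form }\langle A_j(\zeta_j)v,v\rangle\text{ is nondegenerate on }W.
\end{equation}
For $\ell=2$ these are the hypotheses of \cite{Temur}.

\begin{theorem}\label{main}
Assume \eqref{trans} and \eqref{curv}. For $p>\pc$,
\begin{equation}\label{global}
 \Big\|\prod_{j=1}^kE_jf_j\Big\|_{L^p(\R^n)}\le C_p\prod_{j=1}^k\|f_j\|_2 .
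\end{equation}
For $2/k<p<\pc$ and $R\ge1$,
\begin{equation}\label{local}
 \Big\|\prod_{j=1}^kE_jf_j\Big\|_{L^p(B_R)}\le C_pR^{\beta(1/p-1/\pc)}\prod_{j=1}^k\|f_j\|_2 .
\end{equation}
For $p=\pc$ the local estimate holds with constant $C_\eps R^\eps$, for every $\eps>0$.
\end{theorem}

A nondegenerate form is \emph{split} if it has equally many positive and negative eigenvalues.

\begin{theorem}\label{endpoint}
If, in addition, none of the forms in \eqref{curv} is split, then \eqref{global} holds at $p=\pc$.
\end{theorem}

The forms are definite for transverse pieces of elliptic surfaces or of the light cone, and they cannot be split when $n-k$ is odd. In these cases the whole range \eqref{conj} follows. We do not settle the lossless endpoint for split forms; see Section~\ref{splitsection}.

The exponents are sharp. Let $f_j$ be the indicator of a cap with $\ell$ sides of length $R^{-1/2}$ along $W$ and $k-1$ sides of length $R^{-1}$. Then $\|f_j\|_2^2\sim R^{1-\beta}$, and every $|E_jf_j|$ is comparable to $R^{1-\beta}$ on a common box of volume $\sim R^\beta$.

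Our starting point is the scheme of \cite{BejCurv,Temur}, which is built on \cite{GuthII}. We take from it the descent through varieties, the near and far families, and the division into tangent and transverse packets. When no family is far, partitioning gains on varieties of dimension above $\beta$, whereas the direct estimate in that scheme needs dimension $k$. Temur points out the resulting gap for $\ell\ge3$. We close it with a direct estimate valid in every dimension. Guth's visibility theorem \cite{GuthKakeya} attaches an ellipsoid to each cube. If the ellipsoid is thin along $W$, the Kakeya count improves. If it is thick, it confines the relevant frequencies to a small set, and the estimate on the cube improves. The product of the two gains is fixed.

The estimate on a cube is a variant of the localized restriction theorems of \cite{BejLoc,BDH}. We prove it by heat flow, an idea from \cite{BCT}, but we apply the flow to conservation laws instead of tubes. No power of the scale is then lost. Related inequalities for vector fields in narrow cones appear in \cite{ADHRS,BW,DP}. For the endpoint we show that near-extremal sets concentrate on a few thin slabs, using a form of Guth's transverse equidistribution \cite{GuthII}. A $TT^*$ summation in the manner of \cite{KT} finishes the proof.

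\section{Notation and external results}

We write $B_\rho$ for an axis-parallel cube of side $\rho$, and $\Nbh_b(Y)$ for the $b$-neighborhood of $Y$. The spectrum of a function is the support of its Fourier transform. A quantity that is $O_N(K^{-N})$ for every $N$ is denoted $\Rap(K)$.

By compactness and a finite subdivision, it suffices to work near one tuple of frequency points. Translate each point to the origin, and change variables linearly so that the $j$th normal there is $e_j$. When $j$ is understood, a prime deletes the $j$th coordinate. Then $S_j$ is the zero set of $F_j(\zeta)=\zeta_j+\varphi_j(\zeta')$, with $\nabla\varphi_j(0)=0$. Put
\[
 v_j=\nabla F_j,\qquad \A_j=D^2F_j(0),\qquad W_0=\spn\{e_{k+1},\ldots,e_n\}.
\]
The form $\A_j$ is nondegenerate on $W_0$, and is split there exactly when the form in \eqref{curv} is.

Fix a small $\gamma>0$. Constants in $O(\gamma)$ do not depend on $\gamma$, but other implicit constants may. Choose a closed ball $\B$ about the origin on which $|v_j-e_j|\le\gamma$ and $\|D^2F_j-\A_j\|\le\gamma$. From now on
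\[
 E_jf(x)=\int_{\R^{n-1}}e^{i(x'\cdot\xi-x_j\varphi_j(\xi))}\chi(\xi)f(\xi)\,d\xi,
\]
where $\chi$ is a smooth cutoff, constant near $0$, such that $E_jf$ has spectrum in $\frac12\B$. By Plancherel we may normalize $\chi$ so that $\int_{x_j=t}|E_jf|^2\le\|f\|_2^2$ for all $t$. The convolution kernel of $E_jE_j^*$ is $O(|x|^{-1/2})$ by van der Corput's lemma, and it decays rapidly where $|x_j|\le|x|/2$.

Fix a Schwartz function $\psi$ with $|\psi|\ge1$ on the unit cube and with spectrum in a small ball. Let $\psi_Q$ be its copy adapted to a cube $Q$. If $Q$ has side $s\ge1$, then $\psi_QE_jf$ has spectrum in $\B\cap\{|F_j|\le1/s\}$.

\begin{external}[Visibility (Guth \cite{GuthKakeya})]\label{visibility}
Let $X\subset B_\rho$ have positive measure, and let $Q$ run over the cubes of an $s$-grid that meet $B_\rho$, where $s\le\rho$. There are centered ellipsoids $\C_Q$ with
\[
 B(0,cs/\rho)\subset\C_Q\subset B(0,1),\qquad |\C_Q|\gtrsim|X\cap Q|/|X|,
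\]
such that the norms $\|v\|_Q=\sup_{y\in\C_Q}|y\cdot v|$ satisfy
\begin{equation}\label{bezout}
 \sum_{Q:\,\dist(Q,l)\le s}\|v\|_Q\lesssim1
\end{equation}
for every line $l$ with unit direction $v$.
\end{external}

This is a restatement of \cite[Theorem~3 and Lemma~4]{CV}. Rescale to $s=1$ and apply that theorem with $M(Q)^n=\lambda^n|X\cap Q|/|X|$, where $\lambda\ge\rho$. It gives a polynomial of degree $O(\lambda)$, with mollified directional areas $\operatorname{surf}_v(Q)$. The norm $\lambda^{-1}\operatorname{surf}_v(Q)+|v|/\rho$ satisfies \eqref{bezout}, and its unit ball has volume $\lesssim|X|/|X\cap Q|$. Take for $\C_Q$ a fixed multiple of the John ellipsoid of the polar body.

\begin{external}[Polynomial partitioning {\cite[Theorem~1.4]{GuthI}}]\label{partition}
For a finite absolutely continuous measure on $\R^m$ and $D\ge1$, there is a nonzero polynomial $P$ of degree at most $D$ such that $\R^m\setminus Z(P)$ is a disjoint union of $\sim D^m$ open cells of equal measure.
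\end{external}

The complexity of a semialgebraic set is a bound for the number and the degrees of the polynomials describing it.

\begin{external}[Semialgebraic tools]\label{semialgebraic}
The following hold, with all numbers and complexities bounded in terms of the complexity of the data.
\begin{enumerate}
\item Sets defined by first-order formulas are semialgebraic, and projections admit semialgebraic sections. Off a set of lower dimension, a semialgebraic set is a $C^1$ manifold and a semialgebraic function is $C^1$. Functions of one variable are piecewise monotone. The boundary of a subset of $\R^m$ has dimension less than $m$. See \cite{vdD}.
\item Every semialgebraic set is a finite union of semialgebraic pieces in each of which any two points $z,z'$ are joined by a semialgebraic arc of length at most $C_n|z-z'|$. This is the theorem of Kurdyka and Parusi\'nski \cite{KP}.
\end{enumerate}
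\end{external}

\section{Wave packets and covers}

\begin{lemma}[Packets]\label{packets}
For each $j$ and $r\ge1$ there is a Parseval frame $(\phi_T)$ of $L^2(\R^{n-1})$ with the following properties. Each $\phi_T$ is supported in a cap of diameter $O(1/r)$. Unless $E_j\phi_T=0$, it has an axis $l_T$, a line whose direction $v_T$ is a value of $v_j$ on the cap. If $u=E_j\sum c_T\phi_T$ and $Q$ is an $r$-cube in the strip $|x_j|\lesssim r^2$, then
\begin{equation}\label{packetbound}
 \int_{Q\cap\{x_j=t\}}|u|^2+\frac1r\int w_Q|u|^2
 \lesssim_N\sum_T|c_T|^2\Big(1+\frac{\dist(Q,l_T)}r\Big)^{-N}
\end{equation}
for all $t$ and $N$. Here $w_Q$ is any weight that decays rapidly off $Q$ at scale $r$.
\end{lemma}
\begin{proof}
Take smooth cap cutoffs whose squares sum to one, and multiply each by the Fourier basis of a cube containing its support. Integration by parts gives
\[
 |E_j\phi_T(x)|\lesssim_N r^{-(n-1)/2}(1+|x_j|/r^2)^N(1+\dist(x,l_T)/r)^{-N}.
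\]
On a hyperplane $x_j=t$, the contributions of different caps have boundedly overlapping spectra, also after multiplication by $\psi_Q$. Within one cap the axes are $\gtrsim r$ apart, and Cauchy--Schwarz applies. This bounds the first term for every $r$-cube, up to a power of $1+|t|/r^2$. Summing over cubes and integrating in $t$ bounds the second term, since $w_Q$ absorbs that power.
\end{proof}

It is convenient to prove statements about sets, as in the factorization approach of \cite{CHV}. A \emph{system} is a $k$-tuple of linear maps $\mathcal E_j$ from Hilbert spaces to functions on $\R^n$. The $j$th \emph{cost} of a set $Y$ is the squared operator norm
\[
 \w_j(Y)=\|\one_Y\mathcal E_j\|_{\to L^2}^2.
\]
Given $\omega=(\omega_1,\ldots,\omega_k)$, a set $X$ is \emph{$\omega$-coverable} if $X=X_1\cup\cdots\cup X_k$ with $\w_j(X_j)\le\omega_j$. We say that the points of $X_j$ receive color $j$. Costs are monotone and subadditive, so cost vectors add when coverable sets are united.

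Unless stated otherwise, $\mathcal E_j=E_j$. In a \emph{packet system}, $\mathcal E_jc=E_j\sum_{T\in\T_j}c_T\phi_T$ for $c\in\ell^2(\T_j)$, where $\T_j$ is a family of packets. The full families give the same costs as the $E_j$, and smaller families give smaller costs. In all these cases
\begin{equation}\label{trivial}
 \w_j(Y)\le\min(\rho,C|Y|)\qquad(Y\subset B_\rho).
\end{equation}

The link with integrals is the following. For $\|f_j\|_2=1$ and dyadic numbers $\lambda_j\lesssim1$, put
\begin{equation}\label{levels}
 X_\lambda=\{x\in B_R:\lambda_j\le|E_jf_j(x)|^2<2\lambda_j\text{ for all }j\}.
\end{equation}
If $|X_\lambda|>0$, then $X_\lambda$ is not coverable with $\omega_j=\lambda_j|X_\lambda|/2k$, because some color occupies a fraction $1/k$ of it.

\begin{lemma}[Gluing]\label{gluing}
Consider a packet system at scale $r\le\rho$, with $B_\rho\subset B(0,Cr^2)$. Let $Y_a\subset B_\rho$ be sets such that every $r$-cube meets $O(1)$ of them. Suppose that $K\ge1$ and that every axis satisfies
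\[
 \sum_{a:\,\dist(Y_a,l_T)\le Kr}\w_j(Y_a)\le\omega.
\]
Then $\w_j(\bigcup_aY_a)\le2\omega+\Rap(K)\rho$.
\end{lemma}
\begin{proof}
On $Y_a$ keep the packets whose axes pass within $Kr$. Their total contribution is at most $\omega\|c\|_2^2$. For the other packets sum \eqref{packetbound} over the $r$-cubes meeting $B_\rho$. Each coefficient receives weight $O(\rho K^{n-N})$.
\end{proof}

\begin{lemma}[Transport]\label{transport}
In External input~\ref{visibility} let $\rho^{1/2}\le s\le\rho$. Then
\[
 \sum_Q\int\|v_j(\zeta)\|_Q\,|\widehat{\psi_QE_jf}(\zeta)|^2\,d\zeta\lesssim s\|f\|_2^2.
\]
\end{lemma}
\begin{proof}
Center $B_\rho$ at the origin and use packets at scale $s$. After multiplication by $\psi_Q$, different caps still have boundedly overlapping spectra. On each such spectrum $v_j=v_T+O(1/s)$, and $1/s\le s/\rho\lesssim\|v_T\|_Q$. By \eqref{packetbound} the sum is therefore at most a constant times
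\[
 s\sum_T|c_T|^2\sum_Q\|v_T\|_Q(1+\dist(Q,l_T)/s)^{-N}.
\]
The inner sum is bounded, by \eqref{bezout} for the lines parallel to $l_T$.
\end{proof}

\section{Heat flow and thin spectra}

\begin{lemma}[Conservation laws]\label{heat}
Let $1/k\le q<1/(k-1)$. There is $\eta_0>0$ with the following property. Let $u_1,\ldots,u_k$ be positive, bounded, continuous, and integrable on $\R^n$. Suppose that for each $i\le n$ there are an index $\iota(i)\le k$, a number $\tau_i>0$, and continuous $J_i,\Theta_i$ with
\begin{equation}\label{law}
 \partial_iu_{\iota(i)}=\dv J_i+\Theta_i,\qquad
 |J_i|\le\eta_0u_{\iota(i)},\qquad|\Theta_i|\le u_{\iota(i)}/\tau_i.
\end{equation}
Then $\int\prod_ju_j^q\lesssim(\tau_1\cdots\tau_n)^{1-kq}\prod_j\|u_j\|_1^q$.
\end{lemma}
\begin{proof}
We induct on the dimension, the case of dimension zero being trivial. Let $\tau=\tau_n$ be the smallest $\tau_i$. Evolve all the functions by the heat equation; this preserves \eqref{law}. Put
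\[
 \Box=\partial_t-\Delta,\qquad F=\prod_ju_j^q,\qquad y_j=\nabla\log u_j,\qquad m_i=J_i/u_{\iota(i)}.
\]
Direct computation gives $\Box m_i=2(y_{\iota(i)}\cdot\nabla)m_i$ and
\[
 \Box F=F\mathcal Q,\qquad \mathcal Q=q\sum_j|y_j|^2-q^2\Big|\sum_jy_j\Big|^2.
\]
In the $i$th coordinate of $\sum_jy_j$, separate the term $j=\iota(i)$ and apply Cauchy--Schwarz to the other $k-1$ terms. Since $q(k-1)<1$, we get $\mathcal Q\ge2c|y|^2-C\sum_i(y_{\iota(i)})_i^2$. By \eqref{law},
\[
 (y_{\iota(i)})_i=\dv m_i+m_i\cdot y_{\iota(i)}+\Theta_i/u_{\iota(i)}.
\]
Hence, for small $\eta_0$ and with $C_1$ independent of $\eta_0$,
\[
 \mathcal Q\ge c|y|^2-C_1|\nabla m|^2-C_1\tau^{-2}.
\]
Let $\Phi=1-C_1|m|^2$, which lies in $[\frac12,1]$ for small $\eta_0$. Then
\begin{align*}
 \Box(F\Phi)&=F\big(\Phi\mathcal Q+2C_1|\nabla m|^2+O(C_1\eta_0|y||\nabla m|)\big)\\
 &\ge F\big(\tfrac c2|y|^2+C_1|\nabla m|^2-O(C_1\eta_0|y||\nabla m|)-C_1\tau^{-2}\big)
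 \ge-2C_1\tau^{-2}F\Phi.
\end{align*}
Thus $e^{2C_1t/\tau^2}F\Phi$ is a bounded nonnegative supersolution. It dominates the heat evolution of its initial value, so $\int F(0)\lesssim\int F(\tau^2)$.

At time $\tau^2$ put $\bar u_j=\int u_j\,dx_n$. Then $u_j\lesssim\bar u_j/\tau$, and H\"older's inequality gives
\[
 \int F\,dx_n\le\prod_j(\sup_{x_n}u_j)^{q-1/k}\,\bar u_j^{1/k}\lesssim\tau^{1-kq}\prod_j\bar u_j^q.
\]
The functions $\bar u_j$ satisfy the hypotheses in dimension $n-1$.
\end{proof}

\begin{proposition}[Thin spectra]\label{thin}
Let $h_{k+1},\ldots,h_n$ be unit vectors within $O(\gamma)$ of $W_0$, with $|h_{k+1}\wedge\cdots\wedge h_n|\ge\gamma^{2/3}$. Let $s,\tau_{k+1},\ldots,\tau_n>0$. Let $\mathcal G_j\subset L^2(\R^n)$ consist of the functions with spectrum in $\B\cap\{|F_j|\le1/s\}$, and for $j=1$ require also $|h_i\cdot v_1|\le1/\tau_i$ on the spectrum, for all $i>k$. For every $\eps>0$, a bounded set $Y$ is $\omega$-coverable for the system of inclusions $\mathcal G_j\subset L^2$ provided that
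\[
 C_\eps|Y|\le s^k\tau_{k+1}\cdots\tau_n\prod_j\omega_j^{1+\eps}.
\]
\end{proposition}
\begin{proof}
Choose $q$ with $q/(kq-1)=1+\eps$; it lies in the range of Lemma~\ref{heat}. Put $V=s^k\tau_{k+1}\cdots\tau_n$. Let $\mathcal U_j$ be the set of finite sums $\sum_a|g_a|^2$ with $g_a\in\mathcal G_j$ and $\sum_a\|g_a\|_2^2\le1$. We first prove
\begin{equation}\label{thinintegral}
 \int\prod_jU_j^q\lesssim V^{1-kq}\qquad(U_j\in\mathcal U_j).
\end{equation}

For $i\le k$ put $G_i=F_i$, $\iota(i)=i$, and $\tau_i=s$. For $i>k$ put $G_i=h_i\cdot v_1$ and $\iota(i)=1$. The gradients of these functions are $e_i+O(\gamma)$ and $\A_1h_i+O(\gamma)$ respectively. Since $\A_1$ is nondegenerate on $W_0$, their determinant is bounded below.

At a cost depending on a small $\delta$, we may suppose that the $j$th spectrum lies in a ball of radius $\delta$, for each $j$. After a linear change of variables, $\nabla G_i=e_i+O(\delta)$ on the ball with index $\iota(i)$. There
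\[
 G_i(\zeta)-G_i(\tilde\zeta)=(\zeta-\tilde\zeta)\cdot\big(e_i+\mathbf a(\zeta,\tilde\zeta)\big),
\]
where $\mathbf a+e_i$ is the mean of $\nabla G_i$ on the segment from $\tilde\zeta$ to $\zeta$. For $g$ with spectrum in that ball it follows that
\[
 \partial_i|g|^2=\dv J-2\operatorname{Im}\big(\bar g\,G_i(D)g\big),
\]
where $J$ is the sesquilinear multiplier with symbol $-\mathbf a$ applied to $(g,g)$. After a cutoff, $\mathbf a$ is $\delta$ times a normalized bump at scale $\delta$. With $\phi(x)=\delta^n(1+\delta|x|)^{-n-1}$ we therefore have $|J|\lesssim\delta\,\phi*|g|^2$. Also $|g|^2\lesssim\phi*|g|^2$ and $\phi*\phi\lesssim\phi$. These constants do not depend on $\delta$.

For $U_j=\sum_a|g_a|^2$ define
\[
 u_j=\phi*\sum_{a,\alpha}4^{-|\alpha|}\Big|\prod_{i:\,\iota(i)=j}(\tau_iG_i(D))^{\alpha_i}g_a\Big|^2,
\]
where $\alpha$ runs over multi-indices. Since $|\tau_iG_i|\le1$ on the spectrum, $\|u_j\|_1\lesssim1$. Moreover $U_j\lesssim u_j$. The identity above gives \eqref{law} with $|J_i|\lesssim\delta u_{\iota(i)}$. The source term pairs the summands $\alpha$ and $\alpha+e_i$, so $|\Theta_i|\le4u_{\iota(i)}/\tau_i$. For small $\delta$, Lemma~\ref{heat} proves \eqref{thinintegral}.

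Now replace $\mathcal U_j$ by its uniform closure on $\overline Y$, which is convex and, by Arzel\`a--Ascoli, compact. Put $a_j=\omega_j/(2|Y|)$, and let $U_j\in\mathcal U_j$ maximize $\int_Y\log(a_j+U_j)$. The first variation gives
\[
 \int_Y\frac U{a_j+U_j}\le|Y|\qquad(U\in\mathcal U_j).
\]
So $Y\cap\{U_j\le a_j\}$ has $j$th cost at most $\omega_j$. By \eqref{thinintegral}, the uncolored part $Y'$ satisfies
\[
 \frac{|Y'|}{|Y|}\lesssim\Big(\frac{|Y|}{V\prod_j\omega_j^{1+\eps}}\Big)^{kq-1},
\]
so $|Y'|\le|Y|/2$ if $C_\eps$ is large. Repeat this on the uncolored part, using the costs $c\,2^{-i/(k+k\eps)}\omega_j$ at step $i$. They are summable, and only a null set is left.
\end{proof}

\section{Sheets and cell counting}

An \emph{$m$-sheet} over an $m$-dimensional subspace $V$ is a semialgebraic graph
\[
 Z=\{y+G(y):y\in\mathcal O\},
\]
where $\mathcal O\subset V$ is open and $G:\mathcal O\to V^\perp$ is $C^1$ and $\gamma$-Lipschitz. The index $j$ is \emph{far} if $\dist(e_j,V)>10\gamma$, and \emph{near} otherwise. If $t$ indices are far, the \emph{excess} of $Z$ is
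\[
 d=m+t-k.
\]
Call a subspace \emph{admissible} if its unit vectors lie within $O(\gamma)$ of $W_0$. For $z\in Z$ the space
\[
 H(z)=\big(T_zZ+\spn\{e_j:j\text{ far}\}\big)^\perp
\]
is admissible, because each near $e_j$ is within $O(\gamma)$ of $T_zZ$. Its dimension is at least $n-m-t=\ell-d$. In particular $d\ge0$.

\begin{lemma}\label{sheets}
A semialgebraic set of dimension $m$ is a union of sheets of dimension at most $m$. Their number and complexity are bounded in terms of its complexity.
\end{lemma}
\begin{proof}
By induction we may discard sets of lower dimension, so suppose that the set is a $C^1$ manifold. Divide it into parts on which the tangent plane is within $\gamma/(2C_n)$ of a fixed $V$, and apply External input~\ref{semialgebraic}(2). Integrating along arcs shows that each piece is a $\gamma$-Lipschitz graph over a subset of $V$. Off a set of lower dimension, that subset is open and the function is $C^1$.
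\end{proof}

\begin{lemma}[Cells]\label{cells}
Let $Z$ be an $m$-sheet with $m\ge1$, let $X\subset B_\rho\cap\Nbh_b(Z)$, and let $D\le\rho/b$ be a positive integer. Put $D_j=D$ for near $j$ and $D_j=1$ for far $j$. There is a semialgebraic set $Z'$ of dimension less than $m$, with complexity bounded in terms of $D$ and that of $Z$, such that $X\setminus\Nbh_{6b}(Z')$ splits into pieces with these properties.
\begin{enumerate}
\item Each piece lies in a cube of side $\rho/D$ and has measure $\lesssim D^{-m}|X|$.
\item Each $b$-cube meets $O(1)$ pieces, and each line with direction in $v_j(\B)$ passes within $b$ of $O(D_j)$ pieces.
\end{enumerate}
The implicit constants do not depend on $D$ or $Z$.
\end{lemma}
\begin{proof}
Apply External input~\ref{partition} to the image of $\one_X\,dx$ under $\pi_V$. Extend $G$ to $\overline{\mathcal O}$, and let $Z'$ be its graph over $\partial\mathcal O\cup(\mathcal O\cap Z(P))$.

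Suppose that $x\in X$ and that $\pi_Vx$ is within $3b$ of $Z(P)$. Choose $z\in Z$ with $|x-z|<b$. A segment of length less than $4b$ joins $\pi_Vz$ to $Z(P)$. Its first point in $\partial\mathcal O\cup Z(P)$ lifts to a point of $Z'$ within $5b$ of $z$. Hence $x\in\Nbh_{6b}(Z')$.

Sort the remaining points by the cell containing $\pi_Vx$ and the subcube of side $\rho/D$ containing $x$. Points over different cells are at least $6b$ apart, so a ball of radius $O(b)$ meets $O(1)$ pieces. If a line passes within $b$ of a piece, the nearby point of the line lies over the same cell. The zeros of $P\circ\pi_V$ and the subcubes cut the relevant part of the line into $O(D)$ segments, and each accounts for $O(1)$ pieces. If $j$ is far, the direction is at distance at least $9\gamma$ from $V$. As $G$ is $\gamma$-Lipschitz, the line then meets $\Nbh_{2b}(Z)$ in a set of diameter $O(b)$.
\end{proof}

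Suppose in addition that Lemma~\ref{gluing} applies and that $b\ge Kr$. If every piece is $(\omega_j/D_j)_j$-coverable, then
\begin{equation}\label{cellglue}
 X\setminus\Nbh_{6b}(Z')\quad\text{is }(C\omega_j+\Rap(K)\rho)_j\text{-coverable}.
\end{equation}

Fix an $r$-grid. A family of packets at scale $r$ is \emph{tangent on $X$}, with parameters $(d,K,\kappa)$, if each grid cube $Q$ meeting $X$ has an admissible subspace $H_Q$ of dimension $\ell-d$ such that
\[
 |\pi_{H_Q}v_T|\le\kappa/r\quad\text{for every $T$ in the family with }\dist(Q,l_T)\le Kr.
\]

\begin{lemma}[Tangent and transverse packets]\label{dichotomy}
Let $Z$ be a sheet of excess $d\le\ell$, let $X\subset B_\rho\cap\Nbh_b(Z)$, and let $r=\rho^{1/2}$ and $b\ge Kr$. Cut $B_\rho$ into $L^n$ cubes $B$ of side $\rho/L\ge b$. For each $j$ and $B$ there is a family of packets of $E_j$, tangent on $X\cap B$ with $\kappa=Lb/r$, whose cost $\w_{j,B}$ satisfies
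\begin{equation}\label{split}
 \w_j(Y)\lesssim\max_B\w_j(Y\cap B)+\sum_B\w_{j,B}(Y\cap B)\qquad(Y\subset X).
\end{equation}
The constant depends on the complexity of $Z$, but not on $L$.
\end{lemma}
\begin{proof}
Put $\mu=\kappa/r=Lb/\rho$. Call $T$ transverse in $B$ if $\dist(v_T,T_zZ)>\mu$ for some $z\in Z$ within $Cb$ of both $l_T$ and $B$. The other packets form a tangent family: take $H_Q\subset H(z)$ for a point $z\in Z$ within $b$ of $X\cap B\cap Q$.

It remains to see that each $T$ is transverse in $O(1)$ cubes, since \eqref{split} then follows by splitting the coefficients on each $B$. This is a version of \cite[Lemma~5.7]{GuthII}. Consider the points $z\in Z\cap\Nbh_{Cb}(l_T)$ with $\dist(v_T,T_zZ)>\mu$. Their projection to $l_T$ consists of $O(1)$ intervals. Over it choose a semialgebraic section $z(t)=z_0+tv_T+y(t)$, with $y\perp v_T$ and $|y|\lesssim b$. Apart from $O(1)$ values of $t$, we have $z'(t)\in T_{z(t)}Z$ and hence $|y'(t)|>\mu$. Each coordinate of $y$ has $O(1)$ intervals of monotonicity, so $\int|y'|\lesssim b$. The intervals therefore have total length $O(b/\mu)=O(\rho/L)$.
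\end{proof}

\section{The tangential estimate}\label{tangentsection}

For a side length $\rho$ and costs $\omega_j$, we always write
\[
 \Lambda=\prod_{j=1}^k\frac\rho{\omega_j}.
\]
In this section $r\le\rho\le r^2$ and $X\subset B_\rho\subset B(0,Cr^2)$. The first operator of the system uses a family that is tangent on $X$ with parameters $(d,K,\kappa)$, where $\kappa\ge1$. The other operators are $E_2,\ldots,E_k$.

Let $\rho^{1/2}\le s\le r$, with $r/s$ an integer. Refine the $r$-grid to an $s$-grid, each cube $Q$ inheriting the space $H_Q$ of its parent. Take the ellipsoids $\C_Q$ of $X$, and put
\[
 \nu_j(Q)=\min_{\zeta\in\B}\|v_j(\zeta)\|_Q\gtrsim s/\rho.
\]
Let $W_Q$ be the orthogonal complement of the $k$ minimizing vectors. It is admissible. Let $a_1,\ldots,a_\ell$ be orthonormal axes of the ellipsoid $\C_Q\cap W_Q$, with semiaxes $\sigma_i\le1$. The projection of $\C_Q$ to $W_Q^\perp$ has volume $\lesssim\prod_j\nu_j(Q)$, and the central section is the largest one. Hence
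\begin{equation}\label{volume}
 \frac{|X\cap Q|}{|X|}\lesssim\sigma_1\cdots\sigma_\ell\prod_{j=1}^k\nu_j(Q).
\end{equation}
Finally let $\Omega_Q=\{\zeta\in\B:|\pi_{H_Q}v_1(\zeta)|\le C\kappa/s\}$, with $C$ large.

\begin{proposition}[Tangent packets]\label{tangent}
For every $\eps>0$, the set $X$ is coverable with costs $(\omega_1+\Rap(K)\rho,\omega_2,\ldots,\omega_k)$ provided that
\begin{equation}\label{tangentcondition}
 C_\eps\Lambda^\eps|X|\le\Big(\frac{\omega_1}s\Big)^d\Big(\frac s\kappa\Big)^{\ell-d}\prod_j\omega_j.
\end{equation}
To cover only a subset $Y\subset X$, one may multiply the right side
\begin{enumerate}
\item[(a)] by $\vartheta^{-d}$, if $\int_{Y\cap Q}|g|^2\le\vartheta\|g\|_2^2$ for all $Q$ and all $g$ with spectrum in $\Omega_Q$;
\item[(b)] by $\sigma^{-1}$, if each $Q$ meeting $Y$ has an axis $a_i$ with $\sigma_i\le\sigma$ and $|\pi_{H_Q}a_i|\ge\gamma^{1/2}$.
\end{enumerate}
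\end{proposition}
\begin{proof}
Set $\vartheta=1$ or $\sigma=1$ when the corresponding option is not used. For each $Q$ meeting $Y$, choose a set $I$ of $d$ axes whose wedge with an orthonormal basis of $H_Q$ is at least $\gamma^{2/3}$. In case (b), choose $I$ to omit the given axis. This is possible by Cauchy--Binet. Indeed, if $H_Q\subset W_Q$, the squared wedges sum to $1$ over all $I$, and to $|\pi_{H_Q}a_i|^2$ over those omitting $i$. In general $H_Q$ is within $O(\gamma)$ of such a subspace. We obtain $\prod_{i\in I}\sigma_i\ge\sigma^{-1}\sigma_1\cdots\sigma_\ell$.

Let $u=\mathcal E_1c$ with $\|c\|_2=1$, and put $\tau=\omega_1/(\vartheta s)$. Write $\psi_Qu=g_Q^0+g_Q^1+g_Q^2$ according to the frequency regions
\[
 \B\setminus\Omega_Q,\qquad\Omega_Q\cap\{\|v_1\|_Q>1/\tau\},\qquad\Omega_Q\cap\{\|v_1\|_Q\le1/\tau\}.
\]
Packets within $Kr$ of the parent cube do not contribute to $g_Q^0$. The sum of $|\psi_Q|^2$ over the children of one cube is a weight of the kind allowed in \eqref{packetbound}. Summing over the cubes that meet $Y$ therefore gives $\sum_Q\|g_Q^0\|_2^2\le\Rap(K)\rho$. By Lemma~\ref{transport},
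\[
 \sum_Q\int_{Y\cap Q}|g_Q^1|^2\le\vartheta\sum_Q\|g_Q^1\|_2^2\lesssim\vartheta\tau s=\omega_1.
\]

Since $\sigma_ia_i\in\C_Q$, the spectrum of $g_Q^2$ satisfies $|a_i\cdot v_1|\le1/(\tau\sigma_i)$. We apply Proposition~\ref{thin} to $Y\cap Q$. Use the basis of $H_Q$ with lengths $s/(C\kappa)$, the axes $a_i$, $i\in I$, with lengths $\tau\sigma_i$, and the costs
\[
 \omega_j'=\omega_j\nu_j(Q)/s\gtrsim\omega_j/\rho.
\]
The right side of its hypothesis is at least a constant times
\[
 \Lambda^{-\eps}\Big(\frac s\kappa\Big)^{\ell-d}\tau^d\prod_{i\in I}\sigma_i\prod_j\omega_j\nu_j(Q)
 \gtrsim\frac{\Lambda^{-\eps}}{\sigma\vartheta^d}\Big(\frac s\kappa\Big)^{\ell-d}\Big(\frac{\omega_1}s\Big)^d\prod_j\omega_j\cdot\frac{|X\cap Q|}{|X|},
\]
by \eqref{volume}. So \eqref{tangentcondition} gives a cover of $Y\cap Q$ that controls $g_Q^2$ on color $1$, and $\psi_QE_jf$ on color $j\ge2$. Unite these covers. By Lemma~\ref{transport},
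\[
 \sum_Q\omega_j'\|\psi_QE_jf\|_2^2\lesssim\omega_j\|f\|_2^2,
\]
and the same bound for $j=1$ controls the $g_Q^2$. Replacing $\omega$ by a small multiple finishes the proof.
\end{proof}

\section{Descent and induction on the radius}

\begin{proposition}[Local covering]\label{covering}
For every $\eps>0$ there is $C_0$ such that a set $X\subset B_\rho$ is $\omega$-coverable whenever
\begin{equation}\label{coveringcondition}
 C_0\Lambda^\eps|X|\le\omega_1^{\ell/2}\prod_{j=1}^k\omega_j.
\end{equation}
\end{proposition}

Only the curvature of $S_1$ is used. By symmetry, $\omega_1^{\ell/2}$ may be replaced by $\max_j\omega_j^{\ell/2}$.

\begin{proof}
We induct on $\rho$; the hypothesis is used only at sides at most $\rho/2$. By \eqref{trivial} we may assume that all $\omega_j\le\rho$, so that $\rho/\omega_j\le\Lambda$. Put $r=\rho^{1/2}$ and $K=C_1\Lambda^{\eps/4n}$. We shall choose, in this order, degrees $D(n),\ldots,D(1)$, an integer $L$, and then $C_1$ and $C_0$. Errors $\Rap(K)\rho$ are an arbitrarily small multiple of $\min_j\omega_j$ once $C_1$ is large, and we omit them.

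Suppose first that $r\le6^nK\max(L,D(1),\ldots,D(n))$. Then \eqref{coveringcondition} gives
\[
 |X|\le C_0^{-1}\Lambda^{-\eps}\rho^{\beta-1}\omega_1\lesssim\omega_1/C_0,
\]
and color $1$ suffices by \eqref{trivial}. This case includes the base of the induction. In the opposite case the size conditions of Lemmas~\ref{cells} and~\ref{dichotomy} hold below.

Center $B_\rho$ at the origin, and start with the sheet $\R^n$ and $b=Kr$. We treat sheets in order of decreasing dimension. Each sheet $Z$ carries a set $X_Z\subset X\cap\Nbh_b(Z)$, where $Kr\le b\le6^nKr$. The number and complexity of the $m$-sheets will be bounded in terms of $D(n),\ldots,D(m+1)$. It is enough to cover the part of $X_Z$ that is not passed to lower sheets with costs $O(c\,\omega)$, where $c$ is small in terms of those bounds.

\emph{Excess $d>\ell/2$.} Apply Lemma~\ref{cells} with $D=D(m)$. Decompose $Z'$ by Lemma~\ref{sheets}, and pass $X_Z\cap\Nbh_{6b}(Z')$ to the resulting sheets. For a piece $X'$ take $\omega_j'=c\,\omega_j/D_j$ and $\rho'=\rho/D$. Then $\Lambda'\le c^{-k}\Lambda$, and
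\begin{equation}\label{cellgain}
 \frac{(\omega_1')^{\ell/2}\prod_j\omega_j'}{|X'|}
 \gtrsim c^\beta D^{m-\ell/2-(k-t)}\,\frac{\omega_1^{\ell/2}\prod_j\omega_j}{|X|}.
\end{equation}
The exponent of $D$ is $d-\ell/2\ge1/2$. For large $D$ the induction hypothesis covers every piece, and \eqref{cellglue} applies.

\emph{Excess $d\le\ell/2$.} Cut $B_\rho$ into cubes $B$ of side $\rho/L$, and take the ellipsoids of $X$ for this grid. As in \eqref{volume}, the numbers $\nu_j(B)\gtrsim1/L$ satisfy $\prod_{j\ge2}\nu_j(B)\gtrsim|X\cap B|/|X|$. On $B$ use
\[
 \omega_1'=c\,\omega_1,\qquad\omega_j'=c\,\omega_j\nu_j(B)\quad(j\ge2).
\]
Then $\Lambda'\lesssim c^{-k}\Lambda/L$. The gain $L^{-\eps}$ absorbs the constants when $L$ is large, and the induction hypothesis gives a cover $X_Z\cap B=\bigcup_jY_{j,B}$. For $j\ge2$, Lemma~\ref{gluing} and \eqref{bezout} show that $\bigcup_BY_{j,B}$ has cost $O(c\,\omega_j)$.

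Next restrict $E_1$ to the tangent family of Lemma~\ref{dichotomy} for $B$, so that $\kappa\lesssim LK$. Apply Proposition~\ref{tangent} with $s=r$, loss $\eps/2$, and costs $c\,\omega_j/L^n$. Up to constants, the right side of \eqref{tangentcondition} is at least
\[
 K^{-\ell}\omega_1^d\rho^{\ell/2-d}\prod_j\omega_j\gtrsim\Lambda^{-\eps/2}\omega_1^{\ell/2}\prod_j\omega_j.
\]
For large $C_0$ we get a second cover $X_Z\cap B=\bigcup_jY'_{j,B}$. Give color $1$ to $\bigcup_B(Y_{1,B}\cap Y'_{1,B})$, whose cost is $O(c\,\omega_1)$ by \eqref{split}. Give color $j\ge2$ to $\bigcup_B(Y_{j,B}\cup Y'_{j,B})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Normalize $\|f_j\|_2=1$, take the level sets \eqref{levels}, and put $w_j=\lambda_j|X_\lambda|\le R$. As $X_\lambda$ is not $(w_j/2k)_j$-coverable, Proposition~\ref{covering} gives
\[
 |X_\lambda|\gtrsim R^\beta\prod_j(w_j/R)^{\beta/k+\eps}.
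\]
The contribution of $X_\lambda$ to $\int\prod_j|E_jf_j|^p$ is comparable to $|X_\lambda|^{1-kp/2}\prod_jw_j^{p/2}$. The dyadic sizes of $|X_\lambda|$ and of the $w_j$ determine $\lambda$ up to $O(1)$ choices. For $p>2/k$ the sum over the sizes of $|X_\lambda|$ is geometric, and it leaves
\[
 R^{\beta(1-p/\pc)}\prod_j(w_j/R)^a,\qquad a=\frac p2-\Big(\frac{kp}2-1\Big)\Big(\frac\beta k+\eps\Big).
\]
If $p<\pc$ and $\eps$ is small, then $a>0$, and summing in the $w_j$ proves \eqref{local}. The bound at $\pc$ follows from this and the $L^\infty$ bound, by taking $p$ close to $\pc$.

For \eqref{global}, split $\one_YE_jE_j^*\one_Y$ into blocks by a grid of $\rho$-cubes $B$. Use the kernel decay on nonadjacent pairs to get
\[
 \w_j(Y)\lesssim\max_B\w_j(Y\cap B)+\rho^{-1/2}|Y|.
\]
Take $\rho=C\lambda_*^{-2}$, where $\lambda_*=\min_j\lambda_j$. Then some $X_\lambda\cap B$ is not $(cw_j)_j$-coverable. If $|X_\lambda|\ge1$, then $\rho/w_j\lesssim\lambda_*^{-3}$, and Proposition~\ref{covering} gives $\prod_jw_j^{\beta/k}\lesssim\lambda_*^{-3k\eps}|X_\lambda|$. In either case
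\[
 |X_\lambda|\lesssim\lambda_*^{-C\eps}\prod_j\lambda_j^{-\pc/2},
\]
uniformly in $R$. For $p>\pc$ and small $\eps$, the sum of $|X_\lambda|\prod_j\lambda_j^{p/2}$ converges.
\end{proof}

\section{The borderline excess}

From here to Section~\ref{endsection}, no $\A_j$ is split on $W_0$. When $d=\ell/2$, neither \eqref{cellgain} nor \eqref{tangentcondition} has any room to spare. The next estimate supplies some on cubes smaller than $r^2$.

\begin{proposition}\label{borderline}
In the setting of Section~\ref{tangentsection}, let $d=\ell/2$. The conclusion of Proposition~\ref{tangent} holds for $X$ provided that
\[
 C_\eps\Lambda^\eps\kappa^\ell(\rho/r^2)^{1/4}|X|\le\omega_1^{\ell/2}\prod_j\omega_j.
\]
\end{proposition}
\begin{proof}
Choose $s$ with $\rho^{1/2}\le s\le2\rho^{1/2}$ and $r/s$ an integer, and put $\sigma=(s/r)^{1/2}$. Let $Y$ be the part of $X$ in those $s$-cubes that have an axis as in Proposition~\ref{tangent}(b). That proposition covers $Y$.

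To cover $X\setminus Y$, fix an $r$-cube $\mathbf Q$ meeting it. A form that is not split has no totally isotropic subspace of dimension $\ell/2$. By compactness, for small $\gamma$, there is a unit vector $h\in H_{\mathbf Q}$ with $|\langle\A_1h,h\rangle|\ge c$, where $c$ does not depend on $\gamma$. Put $G=h\cdot v_1$, so that $\nabla G=\A_1h+O(\gamma)$.

Let $\mathcal S$ be the set of $s$-cubes in $\mathbf Q$ that meet $X\setminus Y$. For $Q\in\mathcal S$, the component of $h$ along each axis with $\sigma_i\le\sigma$ is less than $\gamma^{1/2}$. So $\C_Q$ contains a vector $\sigma(h+O(\gamma^{1/2}))$, and $\|\nabla G(\zeta)\|_Q\gtrsim\sigma$ for all $\zeta\in\B$. By \eqref{bezout}, every line with direction $\nabla G(\zeta)$ satisfies
\begin{equation}\label{sparse}
 \int_{\text{line}}\sum_{Q\in\mathcal S}|\psi_Q|^2\lesssim s/\sigma.
\end{equation}

Let $g$ have spectrum in $\Omega_{\mathbf Q}\subset\{|G|\le C\kappa/r\}$. Write $g=\sum_\theta g_\theta$ using frequency cubes of side $1/s$. Then
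\[
 \int_{(X\setminus Y)\cap\mathbf Q}|g|^2\lesssim\sum_\theta\int|g_\theta|^2\sum_{Q\in\mathcal S}|\psi_Q|^2.
\]
The spectrum of $g_\theta$ lies in a flat layer normal to a value of $\nabla G$. Its width is $O(\kappa/r+s^{-2})=O(\kappa/r)$, because $s^2\ge\rho\ge r$. On each line in that normal direction, Bernstein's inequality gives $\sup|g_\theta|^2\lesssim(\kappa/r)\int|g_\theta|^2$. With \eqref{sparse} we obtain
\[
 \int_{(X\setminus Y)\cap\mathbf Q}|g|^2\lesssim\frac{\kappa s}{r\sigma}\|g\|_2^2=\kappa\sigma\|g\|_2^2.
\]
Proposition~\ref{tangent}(a), with cubes of side $r$ and $\vartheta=C\kappa\sigma$, now covers $X\setminus Y$, since $d\ge1$.
\end{proof}

\section{Concentration on slabs}

A \emph{slab} of scale $R\ge1$ is a set $B_R\cap\Nbh_{R^{1/2}}(Z)$, where $Z$ is a sheet of excess less than $\ell/2$. Its complexity is that of $Z$. For a number $\omega$, being $\omega$-coverable refers to the vector $(\omega,\ldots,\omega)$.

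\begin{proposition}\label{concentration}
For every $\delta>0$ there are $c>0$, $M_0$, and a complexity bound with the following property. Let $\omega\ge1$, $M\ge M_0$, $X\subset B_{M\omega}$, and $|X|\le\omega^\beta$. Suppose that $|X\cap\Sigma|\le M^{-\delta}\omega^\beta$ for every slab $\Sigma$ of scale $M^\delta\omega$ within that complexity bound. Then $X$ is $M^{-c}\omega$-coverable.
\end{proposition}
\begin{proof}
Otherwise there is a sequence of counterexamples in which $c\to0$, while $M$ and the complexity bound tend to infinity. We suppress the index and pass to subsequences freely. Write $a\lessapprox b$ for $a\le M^{o(1)}b$. A sequence of subsets of $X$ is \emph{critical} if it is not $M^{-\eta}\omega$-coverable for some sequence $\eta\to0$. If for each fixed $\eta>0$ there are such subsets along a subsequence, a diagonal choice gives a critical sequence.

By Proposition~\ref{covering}, critical sets have measure $\gtrapprox\omega^\beta$. It therefore suffices to find a critical set inside a slab of scale $M^\delta\omega$ and bounded complexity.

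\emph{Two minimal choices.} Let $\theta$ be the infimum of the exponents for which, along some subsequence, a critical set lies in a cube of side $M^\theta\omega$. By \eqref{trivial}, $\theta\ge0$. By diagonalization we may replace $X$ by a critical subset of a cube $B_\rho$ with $\rho=M^{\theta+o(1)}\omega\ge\omega$. Center this cube at the origin. If $\rho\le M^{o(1)}$, then $X$ lies in a slab whose sheet is a point. So assume that $\rho\ge M^{c_1}$ with $c_1>0$, and put $r=\rho^{1/2}$.

Let $m$ be the least dimension such that a critical subset lies in $\Nbh_b(Z)$, with $b\lessapprox r$ and $Z$ an $m$-sheet of bounded complexity. Replace $X$ by that subset. We may assume that the excess $d$ is constant. Enlarging $b$, we may also assume that $b\ge Kr$, where $K=M^{o(1)}$ grows fast enough that the errors $\Rap(K)$ are smaller than every power of $M$.

\emph{Reduction to tangent packets when $d\le\ell/2$.} Fix a small $\eta>0$, and apply Lemma~\ref{dichotomy} with $L\sim M^\eta$. By the minimality of $\theta$, all the sets $X\cap B$ are eventually $M^{-\eta'}\omega$-coverable, for some $\eta'>0$. Suppose that, for every $j$ and $B$, the set $X\cap B$ were also $M^{-(n+1)\eta}\omega$-coverable with $E_j$ restricted to its tangent family. Give color $j$ to the points that have color $j$ both in the first cover and in this $j$th tangent cover, and estimate their cost by \eqref{split}. Every other point has, in some tangent cover, a color whose operator is unrestricted. The resulting costs are $O(M^{-\eta'}\omega+M^{-\eta}\omega)$, which contradicts criticality.

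So the supposition fails for some $j$ and $B$. Let $\eta\to0$ diagonally, relabel, and replace $X$ by $X\cap B$. Now $X$ is critical for a system in which $E_1$ is restricted to a family tangent on $X$, with $\kappa\lessapprox1$. If $d>\ell/2$ we keep the full system.

\emph{The case $d\ge\ell/2$ is impossible.} Fix a large integer $D$ and a small $\eta>0$. Apply Lemma~\ref{cells} and \eqref{cellglue}. Either the part of $X$ in $\Nbh_{6b}(Z')$ is not coverable with half the current costs, or some piece is not coverable with the current costs divided by $CD_j$. In the second case repeat the step on that piece, with the same $Z$, $b$, and packets.

After $J$ steps of the second kind we have a set $X'$ in a cube of side $\rho D^{-J}$, with $|X'|\le(CD^{-m})^J\omega^\beta$. It is not coverable with certain costs $\omega_j'\gtrapprox(CD_j)^{-J}\omega$. As in \eqref{cellgain},
\[
 (\omega_1')^{\ell/2}\prod_j\omega_j'\gtrapprox C_2^{-J}D^{J(d-\ell/2)}|X'|,
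\]
where $C_2$ does not depend on $D$. Take $D\ge C_2^8$, and suppose that $D^J$ reaches $M^\eta$. If $d>\ell/2$, the right side is at least $D^{J/4}|X'|$, contrary to Proposition~\ref{covering}. If $d=\ell/2$, Proposition~\ref{borderline} has a gain of $D^{J/4}$ and gives the same contradiction. In both cases $\Lambda\le M^{O(1)}$, and $\eps$ is taken small in terms of $\eta$.

The first alternative therefore occurs while $D^J\lesssim M^\eta$. It gives a subset of $\Nbh_{6b}(Z')$ that is not $M^{-O(\eta)}\omega$-coverable, even for the full system. The complexity of $Z'$ does not depend on $\eta$. Letting $\eta\to0$ and using Lemma~\ref{sheets}, we contradict the minimality of $m$.

\emph{The case $d<\ell/2$.} Proposition~\ref{tangent} with $s=r$ shows that
\[
 \omega^{k+d}\rho^{\ell/2-d}\lessapprox|X|\le\omega^{k+\ell/2}.
\]
Hence $\rho\lessapprox\omega$ and $b\lessapprox\omega^{1/2}$, so $X$ lies in a slab of scale $M^\delta\omega$.
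\end{proof}

\section{Orthogonality of slabs}

In this section the implicit constants may depend on complexity, but the exponents depend only on $n$.

\begin{lemma}[Uncertainty]\label{uncertainty}
Let $h\in\R^{n-1}$ be a unit vector, and let $\Gamma,\Omega\subset\R^{n-1}$ satisfy the following.
\begin{enumerate}
\item The set $\Gamma$ is semialgebraic, and $|h\cdot(z-z')|\le O(\gamma)|z-z'|$ for $z,z'\in\Gamma$.
\item Two points of $\Omega$ whose difference is within angle $\gamma^{1/2}$ of $h$ are at most $\mu$ apart.
\end{enumerate}
If $u$ has spectrum in $\Omega$, then $\int_{\Nbh_b(\Gamma)}|u|^2\lesssim(b\mu)^c\|u\|_2^2$, where $c>0$.
\end{lemma}
\begin{proof}
Assume $b\mu\le1$. Cauchy--Schwarz and Plancherel give the following fact. If the spectrum of $g$ meets every line in some direction in length at most $\mu'$, then a layer of width $b$ normal to that direction carries at most $Cb\mu'\|g\|_2^2$ of $\int|g|^2$. This settles the case of a finite set $\Gamma$, and we induct on the dimension. By Lemma~\ref{sheets}, let $\Gamma$ be an $m$-sheet, the graph of $G$ over $\mathcal O$.

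Put $L=(b\mu)^{-a}$ with $a>0$ small, and $s=Lb\le1/\mu$. Divide $\mathcal O$ into $L^{O(1)}$ sets of bounded complexity on which $DG$ varies by at most $1/L$. The graphs over their boundaries have lower dimension and satisfy (1). By induction, their $Cs$-neighborhoods contribute at most a constant times $L^{O(1)}(s\mu)^{c'}\|u\|_2^2$.

In any $s$-cube $Q$ not contained in one of those neighborhoods, $\Nbh_b(\Gamma)$ lies within $O(b)$ of a tangent plane of $\Gamma$. It thus lies in a layer of width $O(b)$ with normal $h+O(\gamma)$. By (2), the spectrum of $\psi_Qu$ meets each line in that direction in length $O(1/s)$. These cubes contribute $\lesssim(b/s)\sum_Q\|\psi_Qu\|_2^2\lesssim L^{-1}\|u\|_2^2$. Choose $a$ small in terms of $c'$.
\end{proof}

\begin{proposition}[Two slabs]\label{twoslabs}
There is $0<c_0<1/2$ with the following property. Let $\Sigma_1,\Sigma_2$ be slabs of scales $R_1\le R_2$, and let $P_i\subset\Sigma_i$ be at distance $\Delta$ from each other. Then for every $j$,
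\[
 \|\one_{P_1}E_jE_j^*\one_{P_2}\|\lesssim(R_1R_2)^{1/2}\Big(\frac{(R_1R_2)^{1/2}}{R_2+\Delta}\Big)^{c_0}.
\]
\end{proposition}
\begin{proof}
Let $E(t)f$ be the restriction of $E_jf$ to $x_j=t$, and let $\Sigma_i(t)$ be the corresponding slice. We claim that
\begin{equation}\label{slice}
 \|\one_{\Sigma_1(t_1)}E(t_1)E(t_2)^*\one_{\Sigma_2(t_2)}\|\lesssim\theta^{c_0},\qquad\theta=\frac{(R_1R_2)^{1/2}}{|t_1-t_2|}.
\end{equation}
The norm in the proposition is at most the $L^2(dt_1\,dt_2)$ norm of the left side. So \eqref{slice} suffices when $\Delta\lesssim R_2$, and also when $|t_1-t_2|\gtrsim\Delta$ throughout. In the remaining case $|x_j-y_j|\le|x-y|/2$ on $P_1\times P_2$, and the kernel decays rapidly.

To prove \eqref{slice}, assume that $\theta\le1$, $t_2=0$, and $t_1=t$. Each sheet $Z_i$ has an admissible space of normals of dimension greater than $\ell/2$. Since $\A_j$ is nondegenerate on $W_0$, a dimension count gives unit vectors $h_1,h_2\in W_0$, within $O(\gamma)$ of these spaces, with $|\langle\A_jh_1,h_2\rangle|\ge c$. Here $c$ does not depend on $\gamma$. By McShane's extension formula, $Z_i$ lies in a semialgebraic $O(\gamma)$-Lipschitz graph over $h_i^\perp$. As $h_i\perp e_j$, the slice $\Gamma_i$ of this graph at $t_i$ satisfies condition (1) for $h_i$. Moreover $\Sigma_i(t_i)\subset\Nbh_{CR_i^{1/2}}(\Gamma_i)$.

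Use packets at scale $r=\max(R_2,|t|)^{1/2}$, and put $K=\theta^{-1/4}$. Let $\Pi f=\sum\langle f,\phi_T\rangle\phi_T$, summed over the axes within $Kr$ of $\Sigma_2(0)$. By \eqref{packetbound}, $\|\one_{\Sigma_2(0)}E(0)(1-\Pi)\|\le\Rap(K)$. Since $\Pi$ is self-adjoint, it remains to bound $\|\one_{\Sigma_1(t)}E(t)\Pi\|$.

Cut the hyperplane $x_j=t$ into cubes of side $Kr$. On each cube keep only the packets passing within $Kr$. The total error is $\Rap(K)$, and each packet is kept $O(1)$ times. For the cube with center $x'$, the retained frequencies satisfy $x'-t\nabla\varphi_j(\xi)\in\Nbh_{CKr}(\Gamma_2)$. Any two of them therefore satisfy
\[
 |h_2\cdot(\nabla\varphi_j(\xi)-\nabla\varphi_j(\tilde\xi))|\le O(\gamma)|\xi-\tilde\xi|+CKr/|t|.
\]
If $\xi-\tilde\xi$ is within angle $\gamma^{1/2}$ of $h_1$, the left side is at least $c|\xi-\tilde\xi|/2$. Thus condition (2) holds for $h_1$, with $\mu\sim Kr/|t|$. Since $R_1^{1/2}\mu\lesssim K\theta^{1/2}=\theta^{1/4}$, Lemma~\ref{uncertainty} and summation over the cubes prove \eqref{slice}.
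\end{proof}

\section{The endpoint estimate}\label{endsection}

Fix $\delta=c_0/8$, and use only slabs within the complexity bound that Proposition~\ref{concentration} gives for this $\delta$. Suppose that two sets are each covered by $M^\delta$ slabs of scale $M^\delta\omega$, and are at distance $\gtrsim M\omega$. By Proposition~\ref{twoslabs}, the corresponding block of $E_jE_j^*$ has norm at most a constant times
\begin{equation}\label{block}
 M^{3\delta-(1-\delta)c_0}\omega\le M^{-c_0/2}\omega.
\end{equation}

\begin{lemma}[Global concentration]\label{globalstructure}
There is $c>0$ with the following property. Let $X$ be bounded, $|X|\le\omega^\beta$, $\omega\ge1$, and $M\ge M_0$. Then $X=X'\cup X''$, where $X'$ is $CM^{-c}\omega$-coverable and $X''$ lies in at most $M^\delta$ slabs of scale $M^\delta\omega$.
\end{lemma}
\begin{proof}
Put $M_{(i)}=2^iM$ for $0\le i\le i^*$, where $M_{(i^*)}\omega$ exceeds the diameter of $X$. For each $i$, repeatedly remove from $X$ a slab of scale $M_{(i)}^\delta\omega$ that contains measure more than $M_{(i)}^{-\delta}\omega^\beta$ of what is left. At most $M_{(i)}^\delta$ slabs are removed; call their union $U_i$. Let $X''=X\cap\bigcap_iU_i$. Sort the other points into sets $X^i$ according to the largest $i$ with $x\notin U_i$.

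Use nested grids of sides $M_{(i)}\omega$. Proposition~\ref{concentration} applies to $X^i$ in each cube $B$ of the $i$th grid. It gives $X^i=\bigcup_jY_j$ with $\w_j(Y_j\cap B)\le M_{(i)}^{-c}\omega$.

Now split $\one_{Y_j}E_jE_j^*\one_{Y_j}$ into blocks. Pairs of equal or adjacent cubes of the $i$th grid contribute $O(M_{(i)}^{-c}\omega)$. The rest consists, for $i<i'\le i^*$, of pairs of nonadjacent cubes in grid $i'-1$ whose parents are equal or adjacent. Each cube occurs in $O(1)$ such pairs, and $Y_j\subset U_{i'}$. By \eqref{block}, level $i'$ contributes $O(M_{(i')}^{-c_0/2}\omega)$. Sum over $i'$ and then over $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{endpoint}]
Take the level sets \eqref{levels}; no constant below depends on $R$. Those with $|X_\lambda|\le1$ contribute $O(1)$ to $\int\prod_j|E_jf_j|^{\pc}$. For each of the others choose dyadic numbers $\omega$ and $y_j$ with
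\[
 |X_\lambda|\le\omega^\beta\lesssim|X_\lambda|,\qquad y_j\sim\lambda_j\omega^{\beta-1}.
\]
Its contribution is comparable to $\prod_jy_j^{\pc/2}$, and $(\omega,y)$ determines $\lambda$ up to $O(1)$ choices.

Fix $y$. Put $I=\max_j\max(2,y_j,1/y_j)$ and $M=(C_1I)^{C_1}$, with $C_1$ large. Let $X_1,\ldots,X_J$ be level sets with this $y$ whose scales $\omega_1,\ldots,\omega_J$ differ pairwise by factors of at least $M^2$. We claim that, for every $\eps>0$,
\begin{equation}\label{count}
 J^\beta\,\max_jy_j^{\ell/2}\prod_jy_j\lesssim_\eps I^\eps.
\end{equation}

Suppose that this fails with a large constant. For $Y\subset X_i$ and every $j$ we have
\begin{equation}\label{fraction}
 \frac{|Y|}{|X_i|}\lesssim\frac1{y_j\omega_i}\int_Y|E_jf_j|^2.
\end{equation}
Write $X_i=X_i'\cup X_i''$ by Lemma~\ref{globalstructure}. By \eqref{fraction}, $|X_i'|\lesssim IM^{-c}|X_i|$, so $|X_i''|\ge|X_i|/2$. Group the slabs covering $X_i''$ into clusters, joining any two that are within $M\omega_i$. Each cluster lies in a cube of side $CM^2\omega_i$. Let $c_1$ be a small constant, chosen before $C_1$. Since \eqref{count} fails and $\Lambda\le I^{O(1)}$, Proposition~\ref{covering} covers the part of $X_i''$ in cluster $a$ by sets $Y_{i,a,j}$ of costs $c_1Jy_j\omega_i$.

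Fix $j$ and put $T_{i,a}=\omega_i^{-1/2}\one_{Y_{i,a,j}}E_j$. Then $\|T_{i,a}T_{i,a}^*\|\le c_1Jy_j$. For fixed $(i,a)$,
\[
 \sum_{(i',a')\ne(i,a)}\|T_{i,a}T_{i',a'}^*\|\lesssim M^{-c_0/2}.
\]
Indeed, the terms with $i'=i$ are bounded as in \eqref{block}. For $i'\ne i$, Proposition~\ref{twoslabs} gives a total of $O(M^{3\delta}\min(\omega_i/\omega_{i'},\omega_{i'}/\omega_i)^{c_0/2})$, which is summable in $i'$. By Schur's test,
\[
 \sum_{i,a}\|T_{i,a}f_j\|_2^2\le c_1Jy_j+CM^{-c_0/2}\le2c_1Jy_j.
\]
Together with \eqref{fraction} this gives
\[
 \frac J2\le\sum_{i,a,j}\frac{|Y_{i,a,j}|}{|X_i|}\lesssim c_1J,
\]
which is false for small $c_1$. This proves \eqref{count}.

Let $J$ be as large as possible. There are $O(J\log I)$ level sets with the given $y$. Put $G=\prod_jy_j^{1/k}$ and $P=\max_jy_j/G\ge1$. Then \eqref{count} reads $(JG)^\beta P^{\ell/2}\lesssim I^\eps$, and each level set contributes $\sim G^{\beta/(\beta-1)}$. Their total contribution is therefore
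\[
 \lesssim I^{2\eps}G^{1/(\beta-1)}P^{-\ell/(2\beta)}.
\]
If there is any such level set, then $J\ge1$ and so $G\lesssim I^\eps$. Also $I\lesssim P^k\max(G,1/G)$. For small $\eps$ these two facts show that the contribution is $O(I^{-c})$ with $c>0$. There are $O(\log^kI)$ dyadic vectors $y$ for each $I$, and the sum over dyadic $I$ converges.
\end{proof}

\section{The split case}\label{splitsection}

The hypothesis of Theorem~\ref{endpoint} enters only through the choice of $h$ in Proposition~\ref{borderline}. It reflects a real difference in the near-extremal sets. Let $\ell$ be even, write the variables of $W_0$ as $(\eta,\eta')\in\R^{\ell/2}\times\R^{\ell/2}$, and take $\varphi_j=\eta\cdot\eta'$ for all $j$. In the example of the introduction, the sides $R^{-1/2}$ can then be replaced by $R^{-\theta}$ in $\eta$ and $R^{\theta-1}$ in $\eta'$, for any $0\le\theta\le1$. When $\theta\ne1/2$, the resulting boxes do not concentrate on slabs of excess less than $\ell/2$.

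This is an obstruction to Proposition~\ref{concentration}, and not a counterexample to the endpoint inequality. For split forms we have proved that inequality only with the loss $R^\eps$.

\begin{thebibliography}{99}
\bibitem{ADHRS} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch, F. Rindler, and A. Skorobogatova, \emph{Higher integrability for measures satisfying a PDE constraint}, arXiv:2106.03077.
\bibitem{BW} D. Bate and J. Weigt, \emph{Alberti representations, rectifiability of metric spaces and higher integrability of measures satisfying a PDE}, preprint, 2025.
\bibitem{BejMulti} I. Bejenaru, \emph{Optimal multilinear restriction estimates for a class of hypersurfaces with curvature}, Anal. PDE 12 (2019).
\bibitem{BejCurv} I. Bejenaru, \emph{The almost optimal multilinear restriction estimate for hypersurfaces with curvature: the case of $n-1$ hypersurfaces in $\R^n$}, Int. Math. Res. Not. (2022).
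\bibitem{BejLoc} I. Bejenaru, \emph{The multilinear restriction estimate: almost optimality and localization}, 2022.
\bibitem{BC} I. Bejenaru and T. Chan, \emph{The $(n-1)$-linear restriction estimate in $\R^n$ with degenerate curvature}, arXiv:2610.20909.
\bibitem{BDH} D. Beltran, J. Duncan, and J. Hickman, \emph{Localised variants of multilinear restriction}, Publ. Mat.
\bibitem{Bennett} J. Bennett, \emph{Aspects of multilinear harmonic analysis related to transversality}, Contemp. Math. 612 (2014).
\bibitem{BCT} J. Bennett, A. Carbery, and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. 196 (2006).
\bibitem{CHV} A. Carbery, T. H\"anninen, and S. I. Valdimarsson, \emph{Disentanglement, multilinear duality and factorisation for nonpositive operators}, Anal. PDE 16 (2023).
\bibitem{CV} A. Carbery and S. I. Valdimarsson, \emph{The endpoint multilinear Kakeya theorem via the Borsuk--Ulam theorem}, J. Funct. Anal. 264 (2013); numbering as in arXiv:1205.6371.
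\bibitem{DP} G. De Philippis and A. Pigati, \emph{Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds}, arXiv:2601.10647.
\bibitem{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.
\bibitem{GuthKakeya} L. Guth, \emph{The endpoint case of the Bennett--Carbery--Tao multilinear Kakeya conjecture}, Acta Math. 205 (2010).
\bibitem{GuthI} L. Guth, \emph{A restriction estimate using polynomial partitioning}, J. Amer. Math. Soc. 29 (2016).
\bibitem{GuthII} L. Guth, \emph{Restriction estimates using polynomial partitioning II}, Acta Math. 221 (2018).
\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).
\bibitem{KP} K. Kurdyka and A. Parusi\'nski, \emph{Quasi-convex decomposition in o-minimal structures. Application to the gradient conjecture}, Adv. Stud. Pure Math. 43 (2006), 137--177.
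\bibitem{Lee} J. Lee, \emph{An endpoint estimate of the bilinear paraboloid restriction operator}, arXiv:2106.15619.
\bibitem{TaoEnd} T. Tao, \emph{Endpoint bilinear restriction theorems for the cone, and some sharp null form estimates}, Math. Z. 238 (2001).
\bibitem{Tao} T. Tao, \emph{A sharp bilinear restriction estimate for paraboloids}, Geom. Funct. Anal. 13 (2003).
\bibitem{Temur} F. Temur, \emph{The $(n-2)$-linear restriction estimate in $\R^n$}, arXiv:2610.25907.
\bibitem{Tomas} P. Tomas, \emph{A restriction theorem for the Fourier transform}, Bull. Amer. Math. Soc. 81 (1975).
\bibitem{Wolff} T. Wolff, \emph{A sharp bilinear cone restriction estimate}, Ann. of Math. 153 (2001).
\bibitem{Yang} J. U. Yang, \emph{An endline bilinear restriction estimate for paraboloids}, arXiv:2202.13905.
\end{thebibliography}
\end{document}
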